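\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\de{\partial}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\Ric{{\rm Ric}}
\def\ad{{\rm ad}}
\def\uu{\boldsymbol u}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cF{\mathcal F}
\def\cA{\mathcal A}
\def\cU{\mathcal U}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Sharp inviscid damping for stratified shear flows]{Sharp linear inviscid damping for monotone shear flows\\ in the 2D stably stratified regime}
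\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider inviscid stratified fluids on $\T\times\R$, with or without the Boussinesq approximation, linearized around a uniformly monotone shear flow and a general density profile. We prove that the dynamics is uniformly bounded in $H^{1/2}$ if and only if the infimum of the Richardson number exceeds $1/4$. In this case the density and the horizontal velocity decay like $t^{-1/2}$, and the vertical velocity like $t^{-3/2}$, with no smallness or spectral assumption and under optimal regularity. This removes both the closeness to Couette and the loss in the rates from a theorem of Bianchini, Coti Zelati and Dolce. We also identify the leading-order asymptotics of solutions. Below the threshold $1/4$, we obtain decay rates for profiles that vary slowly or satisfy a spectral condition.
\end{abstract}

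\maketitle
\tableofcontents

\section{Introduction}

This paper studies the long-time behavior of small perturbations of shear flows in two-dimensional, inviscid, incompressible stratified fluids. The classical result in the subject is the criterion of Miles \cite{Miles} and Howard \cite{Howard}: if the Richardson number is everywhere larger than $1/4$, no mode grows exponentially. The criterion does not say whether solutions stay bounded or decay. On $\T\times\R$, decay is known for the Couette flow \cite{YL} and, with a loss in the rates, for its small perturbations \cite{BCZD}. We prove it, with the exact rates, for all uniformly monotone flows that satisfy the criterion uniformly.

For $(x,y)\in\T\times\R$ we consider
\begin{equation}\label{eq:main}
\begin{aligned}
(\de_t+U\de_x)(\omega-\beta\de_y\psi)-(U''-\beta U')\de_x\psi&=-R\,\de_xq,\\
(\de_t+U\de_x)q&=\de_x\psi,\\
\Delta\psi&=\omega.
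\end{aligned}
\end{equation}
Here $\omega$ is the vorticity, $(v^x,v^y)=(-\de_y\psi,\de_x\psi)$ is the velocity and $q$ is a scaled density. The coefficients $U,\beta,R$ are real functions of $y$; Section \ref{sub:models} recalls their meaning. Throughout, we assume that for some $C_0\ge1$, of any size,
\begin{equation}\label{H}
U'\geq C_0^{-1},\qquad \norm{U'}_{W^{5,\infty}}+\norm{\beta}_{W^{5,\infty}}+\norm{R}_{W^{5,\infty}}\le C_0.
\end{equation}
The Richardson number is $\Ric(y)=R(y)/U'(y)^2$.

\subsection{Linear inviscid damping and main results}
The $x$-averages are conserved, and we take them to be zero. Solutions may be complex-valued. We write $\uu=(v^x,v^y,q)$, so that $\norm{\uu}_{H^r}\approx\norm{\omega}_{H^{r-1}}+\norm{q}_{H^r}$, and we measure the initial data by
\[
\cN_r=\norm{|\de_x|^{-r}\uu_{in}}_{H^r}\lesssim\norm{\omega_{in}}_{H^{r-1}}+\norm{q_{in}}_{H^r}.
\]

\begin{theorem}\label{thm:main}
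Assume \eqref{H} and $\inf\Ric>1/4$. Then, for every $t\ge0$,
\begin{align}
\norm{\uu(t)}_{H^{1/2}}&\approx\norm{\uu_{in}}_{H^{1/2}},\label{eq:m0}\\
\norm{\uu(t)}_{L^2}&\lesssim\jap{t}^{-\frac12}\cN_1,\label{eq:m1}\\
\norm{v^y(t)}_{L^2}&\lesssim\jap{t}^{-\frac32}\cN_2,\label{eq:m2}
\end{align}
with constants depending only on $C_0$ and $\inf\Ric$. Conversely, assume \eqref{H}. If \eqref{eq:m1}, or the upper bound in \eqref{eq:m0}, holds for all data, then $\inf\Ric>1/4$.
\end{theorem}

For example, the theorem applies to $U=y+\frac12\sin y$ with any constants $\beta\geq0$ and $R>9/16$. The regularity required in \eqref{eq:m1}--\eqref{eq:m2} cannot be lowered (Remark \ref{rem:reg}). The growth of vorticity, proved for Couette in \cite{BCZD}, occurs for all these flows.

\begin{corollary}\label{cor:growth}
Assume \eqref{H} and $\inf\Ric>1/4$. If $0\ne\uu_{in}\in H^1$, then for every $t\geq0$
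\begin{gather*}
\jap{t}^{\frac12}\norm{\de_x\uu_{in}}_{L^2}\lesssim\norm{\omega(t)}_{L^2}+\norm{\nabla q(t)}_{L^2}\lesssim\jap{t}^{\frac12}\norm{\uu_{in}}_{H^1},\\
\norm{\uu(t)}_{L^2}\gtrsim\jap{t}^{-\frac12}\norm{\uu_{in}}_{H^{1/2}}^2/\norm{\uu_{in}}_{H^1}.
\end{gather*}
\end{corollary}

The next result conjugates \eqref{eq:main} to two copies of passive transport and gives the leading term of each unknown. Set
\[
\lambda_\pm(y)=-\tfrac12\pm i\sqrt{\Ric(y)-\tfrac14}.
\]

\begin{theorem}\label{thm:scatt}
Assume \eqref{H} and $\inf\Ric>1/4$. There is an isomorphism $\uu_{in}\mapsto(f_+,f_-)$, from the $H^{1/2}$ data onto the pairs of functions in $H^{1/2}_xL^2_y$ with zero $x$-average, which maps $\uu(t)$ to $f_\pm(x-tU(y),y)$. If $\uu_{in}\in H^1$, then in $L^2$, as $t\to\infty$,
\begin{align*}
q(t,x+tU,y)&=\textstyle\sum_\pm t^{\lambda_\pm}f_\pm+o(t^{-\frac12}),\\
v^x(t,x+tU,y)&=U'\textstyle\sum_\pm\lambda_\pm t^{\lambda_\pm}f_\pm+o(t^{-\frac12}),\\
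\omega(t,x+tU,y)&=(U')^2\textstyle\sum_\pm\lambda_\pm t^{\lambda_\pm+1}\de_xf_\pm+o(t^{\frac12}).
\end{align*}
If $\uu_{in}\in H^2$, then also $v^y(t,x+tU,y)=\sum_\pm\lambda_\pm t^{\lambda_\pm-1}f_\pm+o(t^{-\frac32})$.
\end{theorem}

The cross terms in the squared norms of these sums have zero average in $\log t$. Hence none of the four rates can be improved for any nonzero solution.

Below the threshold there may be unstable eigenvalues, so a further hypothesis is needed. Given $\nu\in(0,1/2)$, we call a \emph{mode} a nonzero distributional solution $\e^{ik(x-ct)}(\psi(y),q(y))$ of \eqref{eq:main} with $k\geq1$, $\Im c\ge0$, $\psi\in L^2$, $q\in H^{-1}$, such that the positive-frequency part of $q\circ U^{-1}$ lies in $H^r$ for some $r>\nu$. For $\Im c>0$ these are the unstable eigenfunctions. For real $c$, the last condition is an outgoing condition at the critical layer: it admits the singularities $(U-c-i0)^\lambda$, whose frequencies are negative.

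\begin{theorem}\label{thm:weak}
Assume \eqref{H} and $\inf\Ric\ge\frac14-\nu^2$ for some $\nu\in(0,1/2)$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\norm{U''}_{L^\infty}+\norm{\beta'}_{L^\infty}+\norm{R'}_{L^\infty}\le\eps_0$, where $\eps_0>0$ depends only on $C_0$ and on a positive lower bound for $\Ric$.
\item[(b)] $U'',\beta',R'\to0$ as $|y|\to\infty$, and there are no modes.
\end{enumerate}
Then, for every $t\ge0$,
\begin{equation}\label{eq:weak}
\norm{\uu(t)}_{L^2}\lesssim\jap{t}^{-\frac12+\nu}\cN_1,\qquad\norm{v^y(t)}_{L^2}\lesssim\jap{t}^{-\frac32+\nu}\cN_2,
\end{equation}
with constants depending on $\nu$ and on the profile. If $\inf\Ric=\frac14-\nu^2$, the exponent in the first estimate is optimal.
\end{theorem}

In particular, (a) covers shears near Couette for every constant $R>0$.

\subsection{Proof strategy and comparison with previous works}
Exponents of the form $\lambda_\pm$ go back to the formal analyses of Booker and Bretherton \cite{BB}, Hartman \cite{Hartman} and Brown and Stewartson \cite{BS}. For Couette, the decay rates were proved for all $R>0$ by Yang and Lin \cite{YL}. The periodic channel was treated by Coti Zelati and Nualart \cite{CZN}, and the nonlinear Boussinesq problem in \cite{BBCZD}.

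The closest work is that of Bianchini, Coti Zelati and Dolce \cite{BCZD}. They take constants $\beta\ge0$ and $R>1/4$, and assume $\norm{U'-1}_{H^6}+\norm{U''}_{H^5}\le\eps\ll1$. They obtain the rates $t^{-\frac12+C\eps}$ and $t^{-\frac32+C\eps}$, for $\uu_{in}\in H^{3/2}$ and $\uu_{in}\in H^{5/2}$ respectively. Theorem \ref{thm:main} removes the smallness, the loss and the extra half derivative. It also allows variable stratification and requires no limiting behavior of the profile at infinity.

To our knowledge, the only other decay result for \eqref{eq:main} beyond Couette is due to Enciso and Nualart \cite{EN}, for the Boussinesq equations in a bounded channel. They prove upper bounds that are pointwise in $y$, with rates depending on $\Ric(y)$, and they need two more $y$-derivatives than \eqref{eq:m1}--\eqref{eq:m2}. They assume that $U''$, $R$ and the data vanish near the walls, together with smallness, sign and spectral conditions on the profile. In particular, flows with $\inf\Ric>1/4$ lie outside their hypotheses. Our results do not contain theirs: we do not treat walls, regions where $R=0$, or pointwise rates. For the compressible Euler equations, Li, Zhang and Zhao \cite{LZZ} recently obtained the Couette rates without loss for slowly varying shears.

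Our proof has three steps. First, we use the symmetric variables and the mixed-term energy of \cite{BCZD}, with a ghost weight as in \cite{Alinhac,Zillinger,BCZD}. We keep $\Ric(y)$ inside the symmetrizer instead of expanding around Couette. The errors are then large, but of lower order. Below the threshold we add an unbounded weight, of a type also used in \cite{BCZD,LZZ}.

Second, we control these errors by a resolvent estimate, in the spirit of Kato's smoothing theory \cite{Kato}. The key observation is that Howard's identity \cite{Howard} bounds the amplitude of the solution at distance $\Im c$ from the critical layer, and that this amplitude is comparable throughout the layer. This gives a quantitative limiting absorption principle. Below the threshold we use compactness instead, as in \cite{WZZ}.

Third, we commute with the vector field of the transport operator, as in \cite{WZZhu}; see also \cite{GNRS}. This costs a small power of $t$, but only in front of a weaker norm of the data. Splitting the data at frequency $t$ then removes the loss.

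\subsection{The Boussinesq and non-homogeneous Euler regimes}\label{sub:models}
Let $\bar\rho(y)$ be the background density and $\mathfrak g$ the gravity, and write the density perturbation as $-\bar\rho'q$. In the Boussinesq approximation with unit reference density, the linearization around $(U,0)$ and $\bar\rho$ is \eqref{eq:main} with $\beta=0$ and $R=-\mathfrak g\bar\rho'$. For the non-homogeneous Euler equations, the curl of the linearized momentum equation is
\[
(\de_t+U\de_x)\nabla\cdot(\bar\rho\nabla\psi)-(\bar\rho U')'\de_x\psi=\mathfrak g\bar\rho'\de_xq.
\]
This gives \eqref{eq:main} with $\beta=-\bar\rho'/\bar\rho$ and $R=\mathfrak g\beta$. Constant $\beta$ and $R$ correspond to the affine and exponential profiles of \cite{BCZD}. As in that paper, our norms carry no density weight.

\subsection{Organization of the paper}
Section \ref{sec:prelim} reduces the problem to one dimension. Section \ref{sec:mono} derives the decay estimates from a resolvent estimate, which is proved in Section \ref{sec:TG}. Section \ref{sec:scatt} deals with scattering and optimality.

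\section{Preliminaries}\label{sec:prelim}

\subsection{Change of coordinates and decoupling}
The Fourier modes in $x$ decouple, and by complex conjugation it suffices to consider $k\ge1$. Set
\[
Y=kU(y),\qquad\Psi=k\psi_k,\qquad\zeta=\frac{\omega_k-\beta\de_y\psi_k}{k(U')^2},\qquad X=(\zeta,q_k).
\]
From now on $\de$ and primes denote $Y$-derivatives, except that primes on $U,\beta,R$ keep their meaning. We write $q$ for $q_k$. Since $\de_y=kU'\de$, system \eqref{eq:main} becomes
\begin{equation}\label{eq:red}
(\de_t+iY)X=BX,\qquad BX=(-iJq+ia\Psi,\ i\Psi),\qquad\zeta=\cL\Psi,
\end{equation}
where
\[
\cL=\de^2+a\de-b,\qquad a=\frac{U''-\beta U'}{k(U')^2},\qquad b=\frac1{(U')^2},\qquad J=\Ric.
\]
We call $(a,b,J)$, viewed as functions of $Y$, the $k$-th \emph{triple}. By \eqref{H}, uniformly in $k$,
\begin{equation}\label{eq:triple}
b\gtrsim1,\qquad\norm{a}_{W^{4,\infty}}+\norm{b}_{W^{4,\infty}}+\norm{J}_{W^{5,\infty}}\lesssim1.
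\end{equation}
Translating a triple preserves \eqref{eq:triple} and changes solutions only by a translation and a phase. If $X(t)$ solves \eqref{eq:red}, so does $\overline{X(-t)}$. We call this \emph{time reversal}.

\subsection{Function spaces and operators}
Let $D=-i\de$, with symbol $\eta$, and let $\Lambda=\jap{D}$. We use the spaces
\[
\cH^s=H^{s-\frac12}(\R)\times H^{s+\frac12}(\R),
\]
with norm $\norm{\cdot}_s$. Recall that multiplication by a $W^{n,\infty}$ function is bounded on $H^s$ for $|s|\le n$.

\begin{lemma}\label{lem:ell}
For $|s|\le3$, the operator $\cL:H^{s+2}\to H^s$ is an isomorphism, and $\cL^{-1}+\Lambda^{-2}$ maps $H^s$ to $H^{s+3}$. The bounds depend only on \eqref{eq:triple}.
\end{lemma}

\begin{proof}
Choose $0<r_0<r_1$ such that $b-ar-r^2$ is positive for $r=r_0$ and negative for $r=r_1$. The interval $[r_0,r_1]$ is forward invariant for the Riccati equation $r'=b-ar-r^2$. Letting the initial point tend to $-\infty$, we find a global solution with values in $[r_0,r_1]$. Then
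\[
\cL=(\de+a+r)(\de-r)=r\,(\de+b/r)\,r^{-1}(\de-r).
\]
Since $r$ and $b/r$ are bounded above and below by positive constants, $\de-r$ and $\de+b/r$ are isomorphisms from $H^1$ to $L^2$. As $r\in W^{1,\infty}$, this proves the first claim for $s=0$.

Now write $\cL=-\Lambda^2+\cK$, where $\cK=a\de+1-b$ maps $H^{s+1}$ to $H^s$ for $|s|\le4$. We have
\[
\cL^{-1}+\Lambda^{-2}=\Lambda^{-2}\cK\cL^{-1}=\cL^{-1}\cK\Lambda^{-2}.
\]
Iterating, the first identity extends the first claim to $0\le s\le 3$, and the second extends it to $-3\le s\le0$. Either identity then gives the second claim.
\end{proof}

The map $z\mapsto kU(z/k)$ preserves $H^r$, $0\le r\le3$, uniformly in $k$. Hence Lemma \ref{lem:ell} gives the following relations for the $k$-th Fourier component of the solution:
\begin{equation}\label{eq:dict}
\norm{\uu_k}_{H^{s+1/2}}\approx k^s\norm{X}_s\quad(-\tfrac12\le s\le\tfrac32),\qquad\norm{v^y_k}_{L^2}\lesssim k^{-\frac12}\norm{X}_{-\frac32}.
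\end{equation}

We split $B=B^0+B^1$, where
\[
B^0X=(-iJq,\,-i\Lambda^{-2}\zeta),\qquad B^1X=(ia\cL^{-1}\zeta,\ i(\cL^{-1}+\Lambda^{-2})\zeta),
\]
and we write $\ad\,T=[\de,T]$.

\begin{lemma}\label{lem:B}
For $|s|\le2$ we have $B^0:\cH^s\to\cH^{s+1}$ and $B^1:\cH^s\to\cH^{s+2}$. For $-1\le s\le0$ and $j=1,2$ we have $\ad^jB^1:\cH^s\to\cH^{s+2}$.
\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{lem:ell}. For the second, let $\cK_j=a^{(j)}\de-b^{(j)}$, which maps $H^{r+1}$ to $H^r$ for $|r|\le2$. Then
\[
\ad\,\cL^{-1}=-\cL^{-1}\cK_1\cL^{-1},\qquad\ad^2\cL^{-1}=2\cL^{-1}\cK_1\cL^{-1}\cK_1\cL^{-1}-\cL^{-1}\cK_2\cL^{-1}.
\]
Both operators map $H^{s-1/2}$ to $H^{s+5/2}$. It remains to note that $a,a',a''$ act boundedly on $H^{s+3/2}$.
\end{proof}

In particular, \eqref{eq:red} generates a group on $\cH^s$ for $|s|\le2$. We also need a standard commutator estimate, which we prove in order to keep track of the regularity.

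\begin{lemma}\label{lem:comm}
Let $f\in W^{n,\infty}$ with $n\ge3$, and let $|p(\eta)|+\jap{\eta}|p'(\eta)|\lesssim\jap{\eta}^r$. If $s$ and $s+r$ belong to $(2-n,n-1)$, then $[p(D),f]$ maps $H^{s+r-1}$ to $H^s$.
\end{lemma}

\begin{proof}
Take $\varphi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\varphi(\cdot-j)=1$. Set $f_l=\varphi(D-l)f$ and $u_j=\varphi(D-j)u$, so that $\norm{f_l}_{L^\infty}\lesssim\jap{l}^{-n}$. The function $[p(D),f_l]u_j=[p(D)-p(j),f_l]u_j$ has frequencies in $j+l+[-2,2]$. Its $H^s$ norm is bounded by a constant times
\[
\jap{l}^{-n}\jap{j+l}^s\sup_\xi|p(\xi)-p(j)|\,\norm{u_j}_{L^2},
\]
where $\xi$ is within distance $2$ of $j$ or of $j+l$. We claim that
\[
\jap{j+l}^s\sup_\xi|p(\xi)-p(j)|\lesssim\jap{l}^\kappa\jap{j}^{s+r-1},\qquad\kappa=\max(1,s,1-s,s+r,1-s-r).
\]
For $|l|\le|j|/2$ this is the mean value theorem. Otherwise $\jap{j},\jap{j+l}\lesssim\jap{l}$, and we bound the two values of $p$ separately. Now sum over $j$ by almost orthogonality, and over $l$ using $\kappa<n-1$.
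\end{proof}

\subsection{Notation and conventions}
A number $\nu$ is \emph{admissible} if either $\nu=0$ and $\inf J>1/4$, or $0<\nu<1/2$ and $\inf J\ge\frac14-\nu^2$. In both cases
\[
\delta:=\left(\inf J+2\nu^2-\tfrac14\right)^{1/2}>0,\qquad\delta\ge\nu.
\]
Implicit constants may depend on the bounds in \eqref{eq:triple}, on $\nu$ and $\delta$, on the parameter $\sigma$ introduced below, and on the constant in \eqref{eq:RE} when that estimate is assumed. They never depend on $k$, $t$ or $c$. The bracket $\jap{\cdot,\cdot}$ is the $L^2$ scalar product.

\section{Monotone shears}\label{sec:mono}

We say that a triple satisfies the \emph{resolvent estimate} if
\begin{equation}\label{eq:RE}
\norm{X}_{-\frac32}\le C\norm{F}_{\frac32}
\end{equation}
whenever $X\in\cH^{-1/2}$, $F\in\cH^{3/2}$ and
\begin{equation}\label{eq:res}
i(Y-c)X=BX+F,\qquad\Im c>0.
\end{equation}
By Lemma \ref{lem:B}, such an $X$ automatically belongs to $\cH^{3/2}$.

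\begin{theorem}\label{thm:mode}
Assume \eqref{eq:triple} and \eqref{eq:RE}, and let $\nu$ be admissible. Solutions of \eqref{eq:red} satisfy, for $t\ge0$,
\begin{equation}\label{eq:decay}
\norm{X(t)}_{-s}\lesssim\jap{t}^{\nu-s}\norm{X(0)}_s,\qquad\nu\le s\le\tfrac32.
\end{equation}
If $\nu=0$, then in addition
\begin{align}
\norm{X(t)}_s&\lesssim\jap{t}^s\norm{X(0)}_s,\qquad0\le s\le2,\label{eq:grow}\\
\norm{\jap{D+t}^2X(t)}_0&\lesssim\jap{t}^{\frac14}\norm{X(0)}_2.\label{eq:prof}
\end{align}
\end{theorem}

\begin{proposition}\label{prop:RE}
Estimate \eqref{eq:RE} holds for the $k$-th triple, uniformly in $k\ge1$, in each of the following cases.
\begin{enumerate}
\item[(i)] $\inf\Ric>1/4$. The constant then depends only on $C_0$ and $\inf\Ric$.
\item[(ii)] The hypotheses of Theorem \ref{thm:weak} hold.
\end{enumerate}
\end{proposition}

These two statements imply the estimates of the introduction.

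\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:weak} and of Corollary \ref{cor:growth}]
By \eqref{eq:dict}, the $k$-th component of the data contributes a quantity comparable to $k^{-1}\norm{X(0)}^2_{r-1/2}$ to $\cN_r^2$. Thus \eqref{eq:decay} with $s=1/2$ and $s=3/2$, squared and summed over $k$, gives \eqref{eq:m1}, \eqref{eq:m2} and \eqref{eq:weak}. When $\nu=0$, the case $s=0$ and time reversal give \eqref{eq:m0}. The converse in Theorem \ref{thm:main} and the optimality in Theorem \ref{thm:weak} follow from Proposition \ref{prop:nec} below.

In the corollary, the upper bound is \eqref{eq:grow} with $s=1/2$. The first lower bound follows from
\[
\norm{X(0)}_{-1/2}\lesssim\jap{t}^{-1/2}\norm{X(t)}_{1/2},
\]
which is \eqref{eq:decay} after time reversal. The second follows from the upper bound, \eqref{eq:m0}, and the inequality $\norm{\uu}_{H^{1/2}}^2\le\norm{\uu}_{L^2}\norm{\uu}_{H^1}$.
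\end{proof}

\subsection{Symmetric variables and the energy functional}
Following \cite{BCZD}, we set
\[
Z=\mathcal TX=(\Lambda^{-\frac12}\zeta,\ i\Lambda^{\frac12}q),
\]
so that $\norm{X}_s=\norm{Z}_{H^s}$. For any Fourier multiplier, $[iY,p(D)]=-p'(D)$. Hence \eqref{eq:red} reads
\begin{equation}\label{eq:Z}
(\de_t+iY)Z=\mathcal B_0Z:=\Lambda^{-\frac12}A\Lambda^{-\frac12}Z+\mathcal TB^1\mathcal T^{-1}Z,
\end{equation}
where
\[
A=\begin{pmatrix}\varsigma/2&-J\\1&-\varsigma/2\end{pmatrix},\qquad\varsigma=D\Lambda^{-1}.
\]
For admissible $\nu$, we define the self-adjoint operator
\[
S=\begin{pmatrix}1&-\varsigma/2\\-\varsigma/2&J+2\nu^2\end{pmatrix}.
\]
Since $\norm{\varsigma}_{L^2\to L^2}\le1$, for every $Z\in L^2$ we have
\begin{equation}\label{eq:coer}
\jap{SZ,Z}\ge\norm{Z_1-\tfrac12\varsigma Z_2}_{L^2}^2+\delta^2\norm{Z_2}^2_{L^2}\gtrsim\norm{Z}^2_{L^2}.
\end{equation}
Moreover,
\[
SA=\begin{pmatrix}0&\frac14\varsigma^2-J\\J-\frac14\varsigma^2&\frac12[\varsigma,J]\end{pmatrix}+\begin{pmatrix}0&0\\2\nu^2&-\nu^2\varsigma\end{pmatrix},
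\]
and the first matrix is skew-adjoint. Using \eqref{eq:coer} and $\delta\ge\nu$, we obtain
\begin{equation}\label{eq:SA}
|\Re\jap{SAZ,Z}|=2\nu^2\left|\Re\jap{Z_1-\tfrac12\varsigma Z_2,Z_2}\right|\le\nu\jap{SZ,Z}.
\end{equation}

Fix $\sigma\in(\frac12,1-\nu)$ and define the weight
\[
m(\eta)=\exp\int_0^\eta\left(\nu\jap{\xi}^{-1}+\jap{\xi}^{-2\sigma}\right)\dd\xi\approx\jap{\eta}^{\nu\,{\rm sgn}\,\eta}.
\]
We set $W=m(D)Z$ and $\norm{X}_{s,m}=\norm{W}_{H^s}$, and we denote the corresponding space by $\cH^s_m$. Thus
\begin{equation}\label{eq:emb}
\cH^{s+\nu}\subset\cH^s_m\subset\cH^{s-\nu}.
\end{equation}
If $(\de_t+iY)X=BX+F$ and $\cF=m\mathcal TF$, then
\begin{equation}\label{eq:W}
(\de_t+iY)W=\Lambda^{-\frac12}(A-\nu)\Lambda^{-\frac12}W-\Lambda^{-2\sigma}W+\mathcal RW+\cF,
\end{equation}
where
\[
\mathcal R=m\mathcal TB^1\mathcal T^{-1}m^{-1}+\Lambda^{-\frac12}[m,A]m^{-1}\Lambda^{-\frac12}.
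\]
Both $m$ and $m^{-1}$ have order $\nu$. Lemma \ref{lem:B} gives $B^1:\cH^{-1}\to\cH^1$, and Lemma \ref{lem:comm} gives $[m,J]:H^{-1/2}\to H^{1/2-\nu}$. Therefore
\begin{equation}\label{eq:Rem}
\mathcal R:H^{\nu-1}\to H^{1-\nu}.
\end{equation}
In particular, \eqref{eq:W} is well posed in $L^2$.

\begin{lemma}\label{lem:energy}
There are $c_1,C_1>0$ such that, for every solution $W\in C_tL^2$ of \eqref{eq:W} with $\cF\in L^1_{t,loc}L^2$, the functional $E=\jap{SW,W}$ satisfies
\begin{equation}\label{eq:energy}
\frac{\dd}{\dd t}E+c_1\norm{W}^2_{H^{-\sigma}}\le C_1\norm{W}^2_{H^{-2}}+2\Re\jap{S\cF,W}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\e^{iYt}W$ is absolutely continuous, and $\e^{iYt}S\e^{-iYt}$ is $C^1$ in operator norm. Hence
\[
\frac{\dd}{\dd t}E=2\Re\jap{S(\de_t+iY)W,W}+\jap{[iY,S]W,W}.
\]
The last term is $O(\norm{W}^2_{H^{-3/2}})$, because $[iY,\varsigma]=-\Lambda^{-3}$.

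We now take the terms of \eqref{eq:W} in turn. With $\widetilde W=\Lambda^{-1/2}W$, the first one gives
\[
\Re\jap{S(A-\nu)\widetilde W,\widetilde W}+\Re\jap{[S,\Lambda^{-\frac12}](A-\nu)\widetilde W,W}\le C\norm{W}^2_{H^{-1}}.
\]
Here we used \eqref{eq:SA} and the bound $[J,\Lambda^{-1/2}]:H^{-1/2}\to H^1$ from Lemma \ref{lem:comm}. The second one gives
\[
-\jap{S\Lambda^{-\sigma}W,\Lambda^{-\sigma}W}-\Re\jap{[S,\Lambda^{-\sigma}]\Lambda^{-\sigma}W,W}\le-c_1\norm{W}_{H^{-\sigma}}^2+C\norm{W}^2_{H^{-1}},
\]
by \eqref{eq:coer}, the bound $[J,\Lambda^{-\sigma}]:H^{-\sigma}\to H^1$, and $2\sigma>1$. The third one is $O(\norm{W}^2_{H^{\nu-1}})$ by \eqref{eq:Rem}.

All errors are thus $O(\norm{W}^2_{H^{\nu-1}})$. Since $-2<\nu-1<-\sigma$, interpolation bounds them by $c_1\norm{W}^2_{H^{-\sigma}}+C_1\norm{W}^2_{H^{-2}}$, and \eqref{eq:energy} follows.
\end{proof}

\subsection{Uniform bounds}
The resolvent estimate allows us to remove the first term on the right of \eqref{eq:energy}.

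\begin{proposition}\label{prop:unif}
Under the assumptions of Theorem \ref{thm:mode}, solutions of \eqref{eq:W} satisfy, uniformly in $T>0$,
\[
\norm{W}_{L^\infty(0,T;L^2)}+\norm{W}_{L^2(0,T;H^{-\sigma})}\lesssim\mathcal D:=\norm{W(0)}_{L^2}+\norm{\cF}_{L^2(0,T;H^\sigma)}.
\]
\end{proposition}

\begin{proof}
Extend $\cF$ by zero for $t>T$. All time integrals below are over $(0,\infty)$. The operator $S^{-1}$ is bounded on $L^2$ by \eqref{eq:coer}. It is also bounded on $H^2$, since $[\de,S^{-1}]=-S^{-1}{\rm diag}(0,J')S^{-1}$.

Let $W^d$ solve the damped equation obtained by adding $-C_1S^{-1}\Lambda^{-4}W^d$ to the right-hand side of \eqref{eq:W}, with $W^d(0)=W(0)$. In \eqref{eq:energy}, the new term contributes $-2C_1\norm{W^d}^2_{H^{-2}}$. Therefore
\[
\norm{W^d}_{L^2_tH^{-\sigma}}\lesssim\mathcal D.
\]
The difference $W^r=W-W^d$ solves \eqref{eq:W} with zero data and forcing $C_1S^{-1}\Lambda^{-4}W^d$, which is $O(\mathcal D)$ in $L^2_tH^2$. By \eqref{eq:emb}, the corresponding forcing $F^r$ in the original variables is $O(\mathcal D)$ in $L^2_t\cH^{3/2}$.

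Let $\cU(t)$ be the group of \eqref{eq:W} on $L^2$, and let $\alpha=\lim_{t\to\infty}t^{-1}\log\norm{\cU(t)}$. Take $\eps>\max(\alpha,0)$. For $\Im c=\eps$, the transforms $\int\e^{ict}X^r\dd t$ and $\int\e^{ict}F^r\dd t$ satisfy \eqref{eq:res}. By \eqref{eq:RE} and Plancherel's theorem,
\[
\norm{\e^{-\eps t}W^r}_{L^2_tH^{-2}}\lesssim\norm{\e^{-\eps t}X^r}_{L^2_t\cH^{-3/2}}\lesssim\mathcal D.
\]
So $\norm{\e^{-\eps t}W}_{L^2_tH^{-2}}\lesssim\mathcal D$. Multiplying \eqref{eq:energy} by $\e^{-2\eps t}$ and integrating, we find, uniformly in $\eps$,
\begin{equation}\label{eq:epsbd}
\sup_{t\geq0}\e^{-2\eps t}\norm{W}_{L^2}^2+\int\e^{-2\eps t}\left(\eps\norm{W}^2_{L^2}+\norm{W}^2_{H^{-\sigma}}\right)\dd t\lesssim\mathcal D^2.
\end{equation}

It remains to show that $\alpha\le0$, for then we may let $\eps\to0$. We use an argument of Datko \cite{Datko}. Suppose that $\alpha>0$, and set $\mathcal V(t)=\e^{-\alpha t}\cU(t)$. Taking $\cF=0$ and letting $\eps\downarrow\alpha$ in \eqref{eq:epsbd}, we get
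\[
t\norm{\mathcal V(t)W_0}_{L^2}^2\le\int_0^t\norm{\mathcal V(t-\tau)}^2\norm{\mathcal V(\tau)W_0}^2_{L^2}\dd\tau\lesssim\alpha^{-1}\norm{W_0}^2_{L^2}.
\]
Thus $\norm{\mathcal V(t)}<1$ for large $t$. This is impossible, because $\cU(t)$ has spectral radius $\e^{\alpha t}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mode}}
Choose $\sigma\in(\frac12,1-\nu)$ such that $\gamma:=1-\frac1{2\sigma}\le\frac18$. We first check that
\begin{equation}\label{eq:adB}
\ad^jB:\cH_m^{\sigma-1}\to\cH^\sigma_m,\qquad j=0,1,2.
\end{equation}
For $B^1$ this follows from Lemma \ref{lem:B} with $s=\sigma-1-\nu$, from \eqref{eq:emb}, and from $2\nu<1$. For $B^0$ it suffices to show that
\[
\norm{mJ^{(j)}q}_{H^{\sigma-1/2}}\lesssim\norm{mq}_{H^{\sigma-1/2}}.
\]
Write $mJ^{(j)}q=J^{(j)}mq+[m,J^{(j)}]q$. By Lemma \ref{lem:comm} with $n=3$, the commutator is bounded by $\norm{q}_{H^{\sigma-3/2+\nu}}\le\norm{q}_{H^{\sigma-1/2-\nu}}$, which is enough. It follows from \eqref{eq:adB} that $B$ is bounded on $\cH^2_m$, so this regularity is propagated.

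Let $X(0)\in\cH^2_m$. The operator $\Gamma=\de+it$ commutes with $\de_t+iY$, and so
\begin{align*}
(\de_t+iY-B)\Gamma X&=(\ad B)X,\\
(\de_t+iY-B)\Gamma^2X&=2(\ad B)\Gamma X+(\ad^2B)X.
\end{align*}
For $T\geq1$, define
\[
\mathsf M_j=\norm{\Gamma^jX}_{L^\infty(0,T;\cH^0_m)}+\norm{\Gamma^jX}_{L^2(0,T;\cH_m^{-\sigma})}.
\]
Since $\sigma-1=-(1-2\gamma)\sigma$, interpolation and H\"older's inequality give
\[
\norm{\Gamma^jX}_{L^2(0,T;\cH^{\sigma-1}_m)}\le T^\gamma\mathsf M_j.
\]
By Proposition \ref{prop:unif} and \eqref{eq:adB},
\[
\mathsf M_0\lesssim\norm{X(0)}_{0,m},\qquad\mathsf M_1\lesssim\norm{X(0)}_{1,m}+T^\gamma\mathsf M_0,\qquad\mathsf M_2\lesssim\norm{X(0)}_{2,m}+T^\gamma(\mathsf M_0+\mathsf M_1).
\]
Interpolating the middle norm, we conclude that
\begin{equation}\label{eq:Gamma}
\norm{\jap{D+t}^2X(t)}_{0,m}\lesssim\norm{X(0)}_{2,m}+\jap{t}^{\frac14}\norm{X(0)}_{0,m}.
\end{equation}
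For $\nu=0$ this gives \eqref{eq:prof}. Since $\jap{\eta}^2\lesssim\jap{\eta+t}^2+t^2$, it also gives \eqref{eq:grow} for $s=2$. The other values of $s$ follow by interpolation with $s=0$.

Now let $t\ge1$ and $0\le s\le3/2$, and let $X(0)\in\cH_m^s$. Distinguishing the cases $|\eta|\ge t/2$ and $|\eta|\le t/2$, we see that
\[
\jap{\eta}^{-s}\lesssim t^{-s}+t^{-2}\jap{\eta+t}^2.
\]
Split $X=X^{lo}+X^{hi}$ into the solutions generated by the parts of $X(0)$ with $|\eta|\le t$ and $|\eta|>t$. By Proposition \ref{prop:unif},
\[
\norm{X^{hi}(t)}_{0,m}\lesssim t^{-s}\norm{X(0)}_{s,m}.
\]
By the same proposition and \eqref{eq:Gamma},
\[
\norm{X^{lo}(t)}_{-s,m}\lesssim t^{-s}\norm{X(0)}_{0,m}+t^{-2}\left(t^{2-s}\norm{X(0)}_{s,m}+t^{\frac14}\norm{X(0)}_{0,m}\right).
\]
Hence $\norm{X(t)}_{-s,m}\lesssim\jap{t}^{-s}\norm{X(0)}_{s,m}$. For $t\le1$ this is immediate from Proposition \ref{prop:unif}. Applying it with $s-\nu$ in place of $s$ and using \eqref{eq:emb}, we obtain \eqref{eq:decay}. \qed

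\section{The Taylor--Goldstein equation}\label{sec:TG}

This section proves Proposition \ref{prop:RE}. After translating the triple, we may assume that $c=i\eps$ with $\eps>0$. Set
\[
w=Y-i\eps,\qquad F=i(F_1,F_2),\qquad\phi=wq.
\]
Equation \eqref{eq:res} reads
\[
w\zeta=-Jq+a\Psi+F_1,\qquad\phi=\Psi+F_2.
\]
Thus $\phi\in H^2$ solves
\begin{equation}\label{eq:TG}
(\cL+V)\phi=h,\qquad V=\frac J{w^2}-\frac aw,\qquad h=\cL F_2+\frac{F_1-aF_2}w.
\end{equation}
Note that $\norm{\cL F_2}_{L^2}+\norm{F_1-aF_2}_{H^1}\lesssim\norm{F}_{3/2}$. By Lemma \ref{lem:ell},
\[
\norm{X}_{-\frac32}\lesssim\norm{\phi}_{L^2}+\norm{q}_{H^{-1}}+\norm{F}_{\frac32}.
\]

\subsection{Away from the critical layer}
Fix $\ell\ge1$, depending only on \eqref{eq:triple}, such that
\[
|V|\le\tfrac12\min\left(\inf b,\ \norm{\cL^{-1}}^{-1}_{L^2\to L^2}\right)\qquad\text{where }|w|\ge\ell.
\]
Let $V_\infty=V\mathbf 1_{|w|\ge\ell}$. By a Neumann series, $(\cL+V_\infty)^{-1}$ is bounded from $L^2$ to $H^2$ and from $H^{-1}$ to $L^2$. If $\eps\ge\ell$, then $V=V_\infty$, and \eqref{eq:RE} follows at once.

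From now on $\eps<\ell$. Let $I=[-2\ell,2\ell]$, and fix a smooth cutoff $\chi$, supported in $I$ and equal to $1$ on $[-\ell,\ell]$. We have
\[
(\cL+V_\infty)(1-\chi)\phi=(1-\chi)h-[\cL,\chi]\phi,\qquad\norm{[\cL,\chi]\phi}_{H^{-1}}\lesssim\norm{\phi}_{L^2(I)}.
\]
Since $|(1-\chi)q|\le|(1-\chi)\phi|$, this gives
\begin{equation}\label{eq:ext}
\norm{X}_{-\frac32}\lesssim\norm{F}_{\frac32}+\norm{\phi}_{L^2(I)}+\norm{\chi q}_{H^{-1}}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:RE} under the Miles--Howard condition}
Here $M:=J-\frac14\ge\delta^2>0$.

\medskip
\noindent\textbf{Localization of the source.}
Set
\[
\phi_1=(\cL+V_\infty)^{-1}(\mathbf 1_{\R\setminus I}h),\qquad\phi_2=\phi-(1-\chi)\phi_1.
\]
Then $\norm{\phi_1}_{H^2}\lesssim\norm{F}_{3/2}$, and
\[
(\cL+V)\phi_2=h_2:=\mathbf 1_Ih+[\cL,\chi]\phi_1.
\]
The function $h_2$ is supported in $I$. Since $|w|^{-1/2}\le|Y|^{-1/2}$ is integrable on $I$ and $H^1\subset L^\infty$,
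\begin{equation}\label{eq:h2}
\mathsf h:=\norm{|w|^{\frac12}h_2}_{L^1}\lesssim\norm{F}_{\frac32}.
\end{equation}

Let $\varrho(Y)=\exp\int_0^Ya$, so that $\varrho\approx1$ on $I$. We claim that $\varrho(|\phi_2'|^2+|\phi_2|^2)$ is integrable. For $Y\ge2\ell$, the function $\Phi=\varrho\,\Re(\phi_2'\bar\phi_2)$ satisfies
\[
\Phi'=\varrho\left(|\phi_2'|^2+(b-\Re V)|\phi_2|^2\right)\ge\varrho\left(|\phi_2'|^2+\tfrac b2|\phi_2|^2\right).
\]
If $\Phi$ were positive at some point, it would remain positive. Then $|\phi_2|$ would increase from a positive value, which contradicts $\phi_2\in L^2$. So $\Phi\le0$, and $\Phi'$ is integrable on $[2\ell,\infty)$. The half-line $Y\le-2\ell$ is treated in the same way.

\medskip
\noindent\textbf{Howard's identity.}
Using the principal branch of the square root, set $G=w^{-1/2}\phi_2$ and $P=wG'$. The equation for $\phi_2$ becomes
\begin{equation}\label{eq:GP}
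G'=\frac Pw,\qquad P'=-\frac Mw\,G-aP+\left(bw+\frac a2\right)G+w^{\frac12}h_2.
\end{equation}
Define the amplitude $\cA=|P|^2+M|G|^2$. Since $\Im w=-\eps$ and $\Im(1/w)=\eps/|w|^2$,
\[
\left(\varrho\,\Im(P\bar G)\right)'=-\eps\varrho\left(b|G|^2+\frac{\cA}{|w|^2}\right)+\varrho\,\Im(w^{\frac12}h_2\bar G).
\]
Outside $I$ we have $|P\bar G|\lesssim(|\phi_2'|+|\phi_2|)|\phi_2|$. By the claim above, $\varrho P\bar G$ therefore tends to zero along sequences going to $\pm\infty$. Integrating over $\R$, we find
\[
\int_I\frac{\eps}{|w|^2}\,\cA\,\dd Y\lesssim\mathsf h\max_I\cA^{\frac12}.
\]
As $\eps<\ell$, the integral $\int_I\eps|w|^{-2}\dd Y=2\arctan(2\ell/\eps)$ lies between $\pi/2$ and $\pi$. Hence
\begin{equation}\label{eq:min}
\min_I\cA\lesssim\mathsf h\max_I\cA^{\frac12}.
\end{equation}

\medskip
\noindent\textbf{Propagation of the amplitude.}
When we differentiate $\cA$ using \eqref{eq:GP}, the two terms containing $1/w$ add up to
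\[
2M\,\Re\frac{P\bar G-\bar PG}{w}=-4M\frac{\eps}{|w|^2}\,\Im(P\bar G).
\]
Consequently, on $I$,
\[
|\cA'|\le C\left(1+\frac\eps{|w|^2}\right)\cA+2|w|^{\frac12}|h_2|\cA^{\frac12}.
\]
The coefficient of $\cA$ is integrable on $I$, uniformly in $\eps$. Gr\"onwall's lemma thus gives
\[
\max_I\cA^{\frac12}\lesssim\min_I\cA^{\frac12}+\mathsf h.
\]
Together with \eqref{eq:min}, this yields $\max_I\cA^{1/2}\lesssim\mathsf h$. By \eqref{eq:h2}, we conclude that $|\phi_2|\lesssim|w|^{1/2}\norm{F}_{3/2}$ on $I$. Adding back $(1-\chi)\phi_1$, we get
\[
\norm{\phi}_{L^2(I)}+\norm{\chi\phi/w}_{L^1}\lesssim\norm{F}_{\frac32}.
\]
Since $q=\phi/w$ and $L^1\subset H^{-1}$, estimate \eqref{eq:ext} gives \eqref{eq:RE}. \qed

\subsection{Proof of Proposition \ref{prop:RE} below the threshold}
Estimate \eqref{eq:RE} does not involve $\nu$. In case (a) we may therefore take $\nu\in(0,1/2)$ to depend only on the given lower bound for $\Ric$.

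Suppose that the statement fails. Then there are integers $k_n$ and solutions $(X_n,F_n,c_n)$ of \eqref{eq:res} for the $k_n$-th triple, with
\[
\norm{X_n}_{-\frac32}=1,\qquad\norm{F_n}_{\frac32}\to0.
\]
In case (b) the profile is fixed. In case (a) it depends on $n$, and the quantity in (a) tends to zero. We translate the $n$-th triple by $\Re c_n$, so that the spectral parameter becomes $i\eps_n$. For large $n$ we have $\eps_n<\ell$. Along a subsequence, $\eps_n\to\eps\ge0$ and the translated triples converge in $C^3_{loc}$ to a triple satisfying \eqref{eq:triple} and $J\ge\frac14-\nu^2$.

Choose $\nu'\in(\nu,\frac12)$ and $\sigma$ with
\[
0<\sigma-\tfrac12<\min\left(\nu'-\nu,\ \tfrac12-\nu'\right),
\]
and let $m$ be the weight associated with $\nu'$ and $\sigma$. Apply Lemma \ref{lem:energy}, with these parameters, to $\e^{\eps_nt}X_n$. Its energy is increasing in time, so by \eqref{eq:emb}
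\[
\norm{X_n}_{-\sigma,m}\lesssim\norm{X_n}_{-2,m}+\norm{F_n}_{\sigma,m}\lesssim1.
\]
A subsequence converges weakly in $\cH_m^{-\sigma}\subset\cH^{-1}$ to a solution $X$ of $i(Y-i\eps)X=BX$ for the limiting triple. By Rellich's theorem, $\phi_n\to\Psi$ in $L^2(I)$ and $\chi q_n\to\chi q$ in $H^{-1}$. Hence \eqref{eq:ext} shows that $X\ne0$. There are two cases.

\medskip
\noindent\textbf{The limiting triple is a translate of one of the original triples.}
This happens in case (b) when $k_n$ and $\Re c_n$ are bounded along a subsequence. Since $X\in\cH_m^{-\sigma}$, we have $\Psi\in L^2$ and $q\in H^{-1}$. Moreover, the positive-frequency part of $q$ lies in $H^r$ with $r=\nu'+\frac12-\sigma>\nu$. Thus $X$ is a mode, contrary to (b).

\medskip
\noindent\textbf{The limiting triple is constant.}
By the formulas for $a,b,J$, this happens in case (a), and in case (b) when $k_n\to\infty$ or $|\Re c_n|\to\infty$. Then $A$ and $S$ are Fourier multipliers. By \eqref{eq:Z}, the function $\widetilde Z=\e^{-\eps\eta}\widehat Z$ is a nonzero solution of the ordinary differential equation
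\[
-\de_\eta\widetilde Z=\left(\jap{\eta}^{-1}A(\eta)+O(\jap{\eta}^{-2})\right)\widetilde Z.
\]
Let $S(\eta)$ be the symbol of the symmetrizer with parameter $\nu$, and let $e(\eta)=S(\eta)\widetilde Z\cdot\overline{\widetilde Z}>0$. Inequality \eqref{eq:SA} also holds for the symbols, so
\[
|e'|\le\left(2\nu\jap{\eta}^{-1}+C\jap{\eta}^{-2}\right)e.
\]
Therefore $|\widehat Z(\eta)|\ge|\widetilde Z(\eta)|\gtrsim\eta^{-\nu}$ for $\eta\ge1$. This gives $m\jap{\eta}^{-\sigma}|\widehat Z|\gtrsim\eta^{\nu'-\sigma-\nu}$, which is not square integrable at $+\infty$. It contradicts $X\in\cH_m^{-\sigma}$. \qed

\section{Scattering and optimality}\label{sec:scatt}

\subsection{Proof of Theorem \ref{thm:scatt}}
Fix $k\geq1$, take $\nu=0$, and let $t\ge1$. Considering separately the cases $|\eta+t|\le t/2$ and $|\eta+t|>t/2$, we obtain, for $|s|\le3/2$,
\begin{equation}\label{eq:symb}
\begin{gathered}
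|t^{-s}\jap{\eta}^s-1|+|t^{-s}\eta\jap{\eta}^{s-1}+1|\lesssim t^{-\frac12}\jap{\eta+t}^2,\\
\jap{\eta}^{-2}\lesssim t^{-2}\jap{\eta+t}^2.
\end{gathered}
\end{equation}
By Lemmas \ref{lem:B} and \ref{lem:comm}, the operator $\mathcal B_0-A\Lambda^{-1}$ maps $H^{-2}$ to $L^2$. Using \eqref{eq:symb} with $s=-1$, we deduce that for every $Z\in H^2$
\begin{equation}\label{eq:resid}
\norm{(\mathcal B_0-t^{-1}A_\infty)Z}_{L^2}\lesssim t^{-\frac32}\norm{\jap{D+t}^2Z}_{L^2},\qquad A_\infty=\begin{pmatrix}-\frac12&-J\\1&\frac12\end{pmatrix}.
\end{equation}
The matrix $A_\infty(Y)$ has eigenvalues $\pm i\mu$, where $\mu=(J-\frac14)^{1/2}\ge\delta$, with eigenvectors $(\lambda_\pm,1)$. In particular,
\[
t^{\pm A_\infty}=\cos(\mu\log t)\pm\mu^{-1}\sin(\mu\log t)A_\infty
\]
is uniformly bounded.

\medskip
\noindent\textbf{The wave operator.}
If $X(0)\in\cH^2$, then \eqref{eq:resid} and \eqref{eq:prof} show that the time derivative of $t^{-A_\infty}\e^{iYt}Z(t)$ is $O(t^{-5/4})$ in $L^2$. So the limit
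\[
Z_\infty=\lim_{t\to\infty}t^{-A_\infty}\e^{iYt}Z(t)
\]
exists in $L^2$. By Theorem \ref{thm:mode} and time reversal, the group $\cU_0(t)$ of \eqref{eq:Z} is bounded on $L^2$, uniformly for $t\in\R$. Hence the limit exists for all $X(0)\in\cH^0$, and $\norm{Z_\infty}_{L^2}\approx\norm{X(0)}_0$. From the definition, replacing $X(0)$ by $X(\tau)$ replaces $Z_\infty$ by $\e^{-iY\tau}Z_\infty$.

To prove that $X(0)\mapsto Z_\infty$ is onto, we use Cook's method. Given $g\in H^2$, set $Z^a(t)=\e^{-iYt}t^{A_\infty}g$. Then
\[
\norm{\jap{D+t}^2Z^a}_{L^2}\lesssim(1+\log t)^2\norm{g}_{H^2}.
\]
By \eqref{eq:resid}, the time derivative of $\cU_0(-t)Z^a(t)$ is integrable in $L^2$. Its limit is a datum with $Z_\infty=g$. The range is therefore dense. It is also closed, and so it is all of $L^2$.

Define $f_{\pm,k}$ by $Z_\infty=i\sum_\pm f_{\pm,k}(\lambda_\pm,1)$. For negative $k$, conjugate and exchange the signs $\pm$. By \eqref{eq:dict},
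\begin{equation}\label{eq:fnorm}
\norm{f_{+,k}}_{L^2_y}+\norm{f_{-,k}}_{L^2_y}\approx|k|^{-\frac12}\norm{\uu_k(0)}_{H^{1/2}}.
\end{equation}
This proves the first assertion of the theorem.

\medskip
\noindent\textbf{The asymptotic formulas.}
Let $X(0)\in\cH^2$. By \eqref{eq:symb} and \eqref{eq:prof}, both $\Lambda^sZ$ and $-D\Lambda^{s-1}Z$ equal $t^sZ+O(t^{s-1/4})$ in $L^2$, for $|s|\le3/2$. By Lemma \ref{lem:ell},
\begin{align*}
\norm{\Psi+\Lambda^{-\frac32}Z_1}_{L^2}&\lesssim\norm{Z}_{H^{-2}}\lesssim t^{-\frac74},\\
\norm{\Psi+\Lambda^{-\frac32}Z_1}_{H^1}&\lesssim\norm{Z}_{H^{-3/2}}\lesssim t^{-\frac32}.
\end{align*}
The unknowns are given by
\[
q=-i\Lambda^{-\frac12}Z_2,\qquad v^x_k=-U'\de\Psi,\qquad v_k^y=i\Psi,\qquad\omega_k=k(U')^2\Lambda^{\frac12}Z_1-\beta v^x_k.
\]
Inserting
\[
\e^{iYt}Z=i\sum_\pm t^{\lambda_\pm+\frac12}f_{\pm,k}(\lambda_\pm,1)+o(1),
\]
we obtain the four formulas for data with finitely many Fourier components, each in $\cH^2$. Such data are dense in $H^1$ and in $H^2$. The general case follows from the uniform bounds in Theorem \ref{thm:main}, Corollary \ref{cor:growth} and \eqref{eq:fnorm}. \qed

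\subsection{Necessity of the threshold}

\begin{proposition}\label{prop:nec}
Assume \eqref{H}, and let $0\le\nu<1/2$ and $s\in\{0,\frac12\}$. Suppose that
\[
\norm{X(t)}_{-s}\le C\jap{t}^{\nu-s}\norm{X(0)}_s
\]
for all $k\ge1$, all $t\ge0$ and all data. Then $\nu$ is admissible.
\end{proposition}

\begin{proof}
Choose $y_k$ with $\Ric(y_k)\to J_*:=\inf\Ric$, and translate the $k$-th triple by $kU(y_k)$. Along a subsequence $k\to\infty$, the triples converge in $C^3_{loc}$ to a constant triple $(0,b_*,J_*)$ with $b_*>0$. By the uniform bounds and the resolvent identity for $\cL^{-1}$, the operators $B$ converge strongly on $\cH^0$. By Duhamel's formula, so do the groups. The assumed estimate therefore holds for the limiting triple.

For that triple, $(\Theta,Q)(t)=\widehat X(t,\eta-t)$ solves, for each $\eta$,
\[
\de_t\Theta=-iJ_*Q,\qquad\de_tQ=-\frac{i\Theta}{b_*+(\eta-t)^2}.
\]
Concentrating the data near $\eta=0$, we deduce that every solution of this system with $\eta=0$ satisfies
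\[
\mathsf z(t):=(t^{-\frac12}\Theta,\ it^{\frac12}Q)=O(t^\nu)\qquad\text{for }t\ge1.
\]
The equation for $\mathsf z$ is
\[
t\,\de_t\mathsf z=\begin{pmatrix}-\frac12&-J_*\\\frac{t^2}{b_*+t^2}&\frac12\end{pmatrix}\mathsf z=\left(A_*+O(t^{-2})\right)\mathsf z,
\]
where $A_*$ is $A_\infty$ with $J=J_*$. The matrix is trace-free, so the fundamental matrix $\Phi(t)$ has constant determinant, and $|\Phi|+|\Phi^{-1}|\lesssim t^\nu$. Then $N=\Phi^{-1}t^{A_*}$ satisfies $|\de_tN|\lesssim t^{2\nu-3}|N|$, and is therefore bounded. Hence $|t^{A_*}|\lesssim t^\nu$.

Finally, $A_*\ne0$ and $A_*^2=\frac14-J_*$. So $|t^{A_*}|$ grows like $t^{\sqrt{1/4-J_*}}$ if $J_*<1/4$, and like $\log t$ if $J_*=1/4$. This forces $J_*>1/4$ when $\nu=0$, and $J_*\ge\frac14-\nu^2$ when $\nu>0$.
\end{proof}

\begin{remark}\label{rem:reg}
Let $\inf\Ric>1/4$. Fix a smooth state with $k=1$ and $v^y\ne0$, and evolve it backward for a time $t$. By \eqref{eq:grow} and time reversal, the resulting datum has $\cN_r\lesssim\jap{t}^{r-1/2}$ for $\frac12\le r\le2$, while its forward evolution at time $t$ is the fixed state. Hence $\cN_1$ in \eqref{eq:m1} cannot be replaced by $\cN_r$ with $r<1$, nor $\cN_2$ in \eqref{eq:m2} by $\cN_r$ with $r<2$.
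\end{remark}

\begin{thebibliography}{99}

\bibitem{Alinhac} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).

\bibitem{BBCZD} J. Bedrossian, R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations}, Comm. Pure Appl. Math. 76 (2023); arXiv:2103.13713.

\bibitem{BCZD} R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime}, Indiana Univ. Math. J. 71 (2022); arXiv:2005.09058.

\bibitem{BB} J. R. Booker and F. P. Bretherton, \emph{The critical layer for internal gravity waves in a shear flow}, J. Fluid Mech. 27 (1967).

\bibitem{BS} S. N. Brown and K. Stewartson, \emph{On the algebraic decay of disturbances in a stratified linear shear flow}, J. Fluid Mech. 100 (1980).

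\bibitem{CZN} M. Coti Zelati and M. Nualart, \emph{Limiting absorption principles and linear inviscid damping in the Euler--Boussinesq system in the periodic channel}, Comm. Math. Phys. (2025); arXiv:2309.08445.

\bibitem{Datko} R. Datko, \emph{Extending a theorem of A. M. Liapunov to Hilbert space}, J. Math. Anal. Appl. 32 (1970).

\bibitem{EN} A. Enciso and M. Nualart, \emph{Linear inviscid damping for stably stratified Boussinesq flows}, arXiv:2510.27278.

\bibitem{GNRS} E. Grenier, T. T. Nguyen, F. Rousset and A. Soffer, \emph{Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method}, J. Funct. Anal. 278 (2020).

\bibitem{Hartman} R. J. Hartman, \emph{Wave propagation in a stratified shear flow}, J. Fluid Mech. 71 (1975).

\bibitem{Howard} L. N. Howard, \emph{Note on a paper of John W. Miles}, J. Fluid Mech. 10 (1961).

\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).

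\bibitem{LZZ} Z. Li, J. Zhang and L. Zhao, \emph{Linear stability and inviscid damping of monotone shear flows for 2D compressible Euler equations}, arXiv:2608.27018.

\bibitem{Miles} J. W. Miles, \emph{On the stability of heterogeneous shear flows}, J. Fluid Mech. 10 (1961).

\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019); arXiv:1704.00428.

\bibitem{WZZhu} D. Wei, Z. Zhang and H. Zhu, \emph{Linear inviscid damping for the $\beta$-plane equation}, Comm. Math. Phys. 375 (2020).

\bibitem{YL} J. Yang and Z. Lin, \emph{Linear inviscid damping for Couette flow in stratified fluid}, J. Math. Fluid Mech. 20 (2018); arXiv:1610.08924.

\bibitem{Zillinger} C. Zillinger, \emph{Linear inviscid damping for monotone shear flows}, Trans. Amer. Math. Soc. 369 (2017).

\end{thebibliography}

\end{document}
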